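\documentclass[a4paper,10pt]{amsart}
\usepackage[a4paper,hmargin=27mm,vmargin=31mm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\hypersetup{hidelinks}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{claim}{}[section]
\renewcommand{\labelenumi}{\arabic{enumi}.}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\supp}{supp}

\title[Sum-free subsets of sets of integers]{A lower bound with exponent $2/13$ for sum-free subsets of sets of integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

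\begin{document}

\begin{abstract}
We show that any $N$ positive integers include $N/3+N^{2/13-o(1)}$ that
form a sum-free set. The exponent previously reported by Han and Zhong
is $1/117$. For integers of size at most $\exp(N^{o(1)})$ we obtain the
exponent $2/11$. Under the generalized Lindel\"of hypothesis, the two
exponents become $1/6$ and $1/5$.
\end{abstract}
\maketitle

\section{Introduction}\label{s1}

A set of integers is called \emph{sum-free} if the equation $x+y=z$ has
no solution in it. We denote by $\mathsf S(N)$ the minimum, over all sets
of $N$ positive integers, of the size of a largest sum-free subset.
The book of Tao and Vu (\cite{TV}) is our general reference for additive
combinatorics.

Erd\H{o}s (\cite{Erdos}) observed in 1965 that the elements $a$ with
$ax\in[1/3,2/3)$ modulo one form a sum-free set, and deduced
$\mathsf S(N)\ge N/3$ by choosing $x$ at random. Alon and Kleitman
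(\cite{AK}) and Bourgain (\cite{Bourgain}) gained $1/3$ and $2/3$,
respectively. Eberhard, Green and Manners (\cite{EGM}) proved that
$\mathsf S(N)=N/3+o(N)$, so the question is how fast $\mathsf S(N)-N/3$
grows.

In 2025, Bedert (\cite[Theorem 1.2]{Bedert}) proved that this difference
is $\gg\log\log N$. In 2026, Han and Zhong (\cite[Theorem 1.1]{HZ1})
obtained the lower bound $c\sqrt{\log N}$, and Zhang (\cite{Zhang}) the
upper bound $O(N/\log N)$. Han and Zhong
(\cite[Theorem 1.1 and Remark 1.2]{HZ2}) then showed that
$N^{1/10000}\le\mathsf S(N)-N/3\ll N^{64/65}$ for large $N$, and reported
that a longer argument gives the exponents $1/117$ and $5/8$. Here we
raise the lower exponent to $2/13$, using only the sets considered by
Erd\H{o}s.

\begin{theorem}\label{t1}
Let $\varepsilon>0$ and let $N$ be sufficiently large. Every set $A$ of
$N$ positive integers satisfies
$\max_{x\in\mathbb R/\Z}\#\{a\in A:ax\in[1/3,2/3)\}\ge N/3+N^{2/13-\varepsilon}$.
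Consequently,
\[
 \mathsf S(N)\ge N/3+N^{2/13-\varepsilon}.
\]
\end{theorem}

A finite set is \emph{dissociated} if its subset sums are distinct, and
$\dim A$ denotes the largest size of a dissociated subset of $A$. We have
$\dim A\ll\log(2\max A)$. The next result therefore covers all sets of
subexponential size, among them the sets behind the upper bounds in
\cite{Zhang} and \cite[Theorem 1.1]{HZ2}.

\begin{theorem}\label{t2}
For every $\varepsilon>0$ there is $\varepsilon'>0$ such that the exponent
$2/13$ in Theorem \ref{t1} can be replaced by $2/11$ for all sets $A$ with
$\dim A\le N^{\varepsilon'}$.
\end{theorem}

The exponents $2/13$ and $2/11$ improve to $1/6$ and $1/5$ if every
nonprincipal character $\psi$ to a prime modulus $p$ satisfies
\begin{equation}\label{GLH}
 \sum_{n\le y}\psi(n)\ll_\varepsilon y^{1/2}p^\varepsilon
 \qquad(y\ge1,\ \varepsilon>0),
\end{equation}
as the generalized Lindel\"of hypothesis implies. We do not determine the
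order of $\mathsf S(N)-N/3$, and we do not claim that any of these
exponents is sharp.

\medskip
In Section \ref{s2}, we deduce both theorems from two lemmas. The first
finds a large subset of small dimension in a counterexample, and the
second says that such a subset cannot be large. Section \ref{s3} constructs
a nonnegative majorant and transfers it to a lattice. The majorant
combines Bourgain's sieve (\cite{Bourgain}) with an Euler product of the
kind used by Han and Zhong (\cite[Section 3]{HZ2}). The use of points of
prime order also comes from \cite{HZ2}, and the use of dimension from
\cite{Bedert}. Section \ref{s4} contains an inequality for measures of
small energy and a consequence of the large sieve. We prove the first
lemma in Section \ref{s5}, adapting ideas of Roth (\cite{Roth}) and of
Bateman and Katz (\cite{BK}). We prove the second in Section \ref{s6}, by
alternately dividing and multiplying the torsion points at which an
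exponential sum is large.

\section{Proof of the main theorems}\label{s2}

Let $\T=\mathbb R/\Z$ and $e(x)=\exp(2\pi ix)$. We write $\#E$ for
cardinality, $|E|$ for Haar probability measure, and $\|\mu\|$ for the
total mass of a positive measure $\mu$.

Fix $0<\theta<1$. For the rest of the paper, $A$ runs through a sequence
of sets of positive integers with $N=\#A\to\infty$ and
\begin{equation}\label{e0}
 F(x):=\#\{a\in A:ax\in[1/3,2/3)\}-N/3\le T:=N^\theta
 \qquad\text{for all }x\in\T.
\end{equation}
We put $X=A\cup(-A)$ and $C(x)=\sum_{a\in X}e(ax)$. All other objects may
depend on $A$. The notation $y\lesssim z$ means $|y|\le N^{o(1)}z$ along
the sequence, uniformly in all running variables, and $y\approx z$ means
$y\lesssim z\lesssim y$. We pass to subsequences freely.

The next two lemmas are proved in Sections \ref{s5} and \ref{s6}.

\begin{lemma}\label{l1}
Suppose that $\theta<1/5$. Along a subsequence, there are sets
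$B\subset X$ with $\dim B\lesssim1$ and $\#B\gtrsim N/T$.
\end{lemma}

\begin{lemma}\label{l2}
If $B\subset X$ and $\dim B\lesssim1$, then $\#B\lesssim T^{11/2}$.
Under \eqref{GLH}, we have $\#B\lesssim T^5$.
\end{lemma}

\begin{proof}[Proof of Theorems \ref{t1} and \ref{t2}]
If Theorem \ref{t1} fails, then some sequence satisfies \eqref{e0} with
$\theta<2/13$. The two lemmas give $N/T\lesssim T^{11/2}$ along a
subsequence, which is a contradiction. If Theorem \ref{t2} fails, then
some sequence with $\dim A\lesssim1$ satisfies \eqref{e0} with
$\theta<2/11$. This contradicts Lemma \ref{l2} with $B=A$. The conditional
exponents follow in the same way.
\end{proof}

We shall make several extremal choices by means of the following
observation.

\begin{lemma}\label{l3}
Attach to each $A$ a set of pairs $(\kappa,x)$ of positive numbers, such
that $|\log x|\ll\log N$ whenever $\kappa\ge1/N$. Suppose that pairs with
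$\kappa\gtrsim1$ can be chosen. Then, along a subsequence, there is such a
choice $(\kappa,x)$ for which every choice $(\kappa',x')$ with
$\kappa'\gtrsim1$ satisfies $x'\gtrsim x$.
\end{lemma}

\begin{proof}
Let $x_i$ be the infimum of $x$ over the pairs with $\kappa\ge N^{-1/i}$.
Along a diagonal subsequence, $\log x_i/\log N$ has a limit $a_i$ for
every $i\in\N$. The $a_i$ are nondecreasing and have a finite limit $a$.
Letting $i$ grow slowly with $N$ gives a choice with $\kappa\gtrsim1$ and
$x\approx N^a$. For each fixed $i$, any other such choice eventually has
$x'\ge x_i$. Hence $x'\gtrsim N^a$.
\end{proof}

\section{Estimates for Fourier series on a lattice}\label{s3}

Let $\chi$ be the nonprincipal character modulo $3$, let $\tau$ be the
divisor function, and put $\varrho(k)=\sum_{h\mid k}\chi(h)$. Then
$0\le\varrho\le\tau$, $\varrho(1)=1$, and
\begin{equation}\label{e1}
 \varrho(k)=0\quad\text{if some prime $p\equiv2\pmod3$ divides $k$ exactly once.}
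\end{equation}
We use without comment the bounds $\tau(k)\ll_\varepsilon k^\varepsilon$ and
$\sum_{k\le y}\tau(k)^j\ll_jy(\log2y)^{O_j(1)}$.

\begin{lemma}\label{l4}
For each $Q\ge2$ there is a function $V$ on $\T$, even almost everywhere,
with $0\le V\ll N\log Q$, $\widehat V(0)\ll T\log Q$, and
\[
 \widehat V(n)=\sum_{k\ge1}\frac{c(k)}k\one_X(n/k)\qquad(n\ne0),
\]
where $|c(k)|\le\tau(k)$ for all $k$ and $c(k)=\varrho(k)$ for $k\le Q$.
Moreover, there is a function $R(x)=\sum_{k>Q}c'(k)C(kx)/k$ in $L^2(\T)$,
with $|c'(k)|\le1$, such that
\begin{equation}\label{e2}
 |C(qx)+R(qx)|\le qV(x)
\end{equation}
almost everywhere, for every integer $1\le q\le Q$.
\end{lemma}

\begin{proof}
The function $H=\frac{2\pi}{\sqrt3}(T-F)$ is nonnegative, and its Fourier
series is $\widehat H(0)+\sum_{k\ge1}\chi(k)C(kx)/k$. Let $h$ run over the
positive integers with no prime factor exceeding $Q$. Put
$V_0(x)=\sum_hH(hx)/h$ and $V=V_0+\widehat V_0(0)$. The first assertions
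follow from $\sum_h1/h\ll\log Q$. Next, multiply $H(hx)-\widehat H(0)$ by
$\chi(h)/h$ and by the M\"obius function of $h$, and sum over $h$. The
result has the form $C+R$, so $|C+R|\le V$. Since $V_0(qx)\le qV_0(x)$, we
obtain \eqref{e2}.
\end{proof}

For $Q=N^{10}$, Parseval's identity applied to each $a\in X$ gives
$\|R\|_2\le1/N$. Therefore
\begin{equation}\label{e3}
 \|C\|_1\lesssim T.
\end{equation}

In the rest of this section, and in Sections \ref{s4} and \ref{s6}, we
assume that $B\subset X$ has size $N_0\ge T$ and that
\begin{equation}\label{max}
 \Delta:=\dim B\lesssim1,\qquad\text{and}\qquad
 \#B'\lesssim N_0\ \text{ whenever $B'\subset X$ and $\dim B'\lesssim1$}.
\end{equation}
Choose a dissociated subset $\{b_1,\dots,b_\Delta\}$ of $B$, and define
$\pi(x)=\sum_ib_ix_i$ on $\mathbb R^\Delta$. Then
$B\subset\pi(\{-1,0,1\}^\Delta)$. Set $L=\exp((\log N)^2)$ and $Z=N^{10}$.
Let $\mathcal R_t$ be the real span of the integer vectors in $\ker\pi$ of
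Euclidean norm at most $L^t$. There is an integer $3\le t\le\Delta+3$ with
$\mathcal R_t=\mathcal R_{t+1}$. Let $\Lambda$ be the orthogonal projection
of $\Z^\Delta$ to $\mathcal R_t^\perp$. This is a lattice of rank $r$, where
$1\le r\le\Delta$, and $\pi(\Lambda)\subset\Z$. With $\eta=L^{-t\Delta}$,
every nonzero $\alpha\in\Lambda$ satisfies
\begin{equation}\label{e4}
 |\alpha|\ge\eta,\qquad\text{and}\qquad
 \pi(\alpha)\ne0\ \text{ if }|\alpha|\le L^3.
\end{equation}
To see this, take a basis of $\mathcal R_t$ consisting of integer vectors
of norm at most $L^t$. Together with an integer lift of $\alpha$, it spans
a parallelepiped of volume at least $1$, which gives the first assertion.
The lift can be chosen with norm at most $|\alpha|+\Delta L^t$, so the
second follows from $\mathcal R_t=\mathcal R_{t+1}$.

By \eqref{e4}, a ball of radius $y$ contains at most $(1+2y/\eta)^r$ points
of $\Lambda$. It also follows that
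\begin{equation}\label{e5}
 \#\{p\text{ prime}:\alpha\in p\Lambda\}\lesssim1
 \qquad\text{if }0<|\alpha|\le\exp(N^{o(1)}).
\end{equation}

For $\gamma\in\mathbb Q\Lambda$, let $\den\gamma$ be the least $d\in\N$ with
$d\gamma\in\Lambda$. Define
\[
 \cX=\{\gamma\in\mathbb Q\Lambda:\pi(\gamma)\in X,\ |\gamma|\le L,\
 \den\gamma\le Z^2\}.
\]
This set is symmetric, and $\pi$ is injective on it by \eqref{e4}. Let $\G$
be the torus dual to $\Lambda$, and let $W_s(\alpha)=\exp(-|\alpha|^2/s^2)$.
For $d\in\N$, $0<s\le N^2$ and $\xi\in\G$, put
\[
 C_{d,s}(\xi)=\sum_{\substack{\gamma\in\cX\\ \den\gamma\mid d}}
 W_s(d\gamma)e(\xi\cdot d\gamma),\qquad
 C^*_{d,s}(\xi)=\sum_{\substack{\gamma\in\cX\\ \den\gamma=d}}
 W_s(d\gamma)e(\xi\cdot d\gamma).
\]
Sorting by denominators and applying M\"obius inversion, we get
\begin{equation}\label{e6}
 C_{d,s}(\xi)=\sum_{bu=d}C^*_{b,s/u}(u\xi),\qquad
 |C^*_{b,s}(\xi)|\le\sum_{g\mid b}|C_{b/g,s/g}(g\xi)|.
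\end{equation}
Finally, take $V$ from Lemma \ref{l4} with $Q=LZ^2/\eta$, so that
$\log Q\lesssim1$, and define
\[
 M_{d,s}=\widehat V(0)+1+\sum_{k\le Q}\frac{\varrho(k)}kC_{dk,s}.
\]

A trigonometric polynomial $U$ on $\G$ is \emph{admissible} if $U\ge0$,
$\widehat U\ge0$, $\widehat U(0)\lesssim T$, $U(0)\lesssim N_0$, and its
frequencies have norm at most $\exp(N^{o(1)})$. In that case the polynomial
$U_m$ defined by $\widehat U_m(\alpha)=\widehat U(m\alpha)$ is admissible
for every $m\in\N$. So is $\xi\mapsto U(u\xi)$ when $u\in\N$ and
$\log u\lesssim1$. We write $\bar s$ for the largest integer power of
$1+1/r$ not exceeding $s$.

\begin{lemma}\label{l5}
For $d\le Z$ and $s\le N^2$, the polynomial $M_{d,s}$ is admissible. If
also $q\in\N$ and $dq\le Z$, then $|C_{dq,s}|\le3qM_{d,\bar s}$.
\end{lemma}

\begin{proof}
Let $\mathcal B=\{\alpha\in\Lambda:|\alpha|\le L\}$, so that
$\log\#\mathcal B\lesssim1$. Fix a nonzero integer $x$, and consider the
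integers $k\ge0$ for which $kx=\pi(\alpha_k)$ with some
$\alpha_k\in\mathcal B$. The vector $\alpha_k$ is unique by \eqref{e4}. Call
such a $k\ge1$ \emph{irregular} if $\den(\alpha_k/k)>Z$.

\begin{claim}\label{c1}
The sum of $\tau(k)/k$ over the irregular $k$ is $\lesssim Z^{-1/2}$.
\end{claim}
\begin{proof}[Proof of \ref{c1}]
Every irregular $k$ exceeds $Z$. We show that $O(Y/Z)$ of them lie in any
interval $(Y,2Y]$. This is clear if no two are within distance $Z$.
Otherwise $zx=\pi(\beta)$ for some $1\le z\le Z$ and $\beta\in\Lambda$ with
$0<|\beta|\le2L$. Put $h=L^2/|\beta|\ge L/2$. Whenever $|k-k'|\le h$, it
follows from \eqref{e4} that
\[
 z(\alpha_k-\alpha_{k'})=(k-k')\beta.
\]
Taking $k'=0$ shows that every irregular $k$ exceeds $h$. Taking norms
shows that an interval of length $h$ contains at most $1+2Zh/L$ of the
integers $k$. This gives the count. By Cauchy--Schwarz, the interval
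$(Y,2Y]$ therefore contributes
$\ll(\log Y)^{3/2}\min\{1/Z,\#\mathcal B/Y\}^{1/2}$. It remains to sum over
powers of two $Y$.
\end{proof}

For $H\in L^2(\T)$, extend $\widehat H$ by zero to $\mathbb Q$ and put
\[
 H^{d,s}(\xi)=\sum_{\alpha\in\Lambda}
 \widehat H(\pi(\alpha)/d)W_s(\alpha)e(\xi\cdot\alpha).
\]
The functions $W_s$ and $3W_{\bar s}-W_s$ are positive definite, as one
sees from their Fourier transforms on $\mathbb R^r$ and the inequality
$(1+1/r)^r<3$. Hence $H\ge0$ implies $0\le H^{d,s}\le3H^{d,\bar s}$.

For $H\in\{V,C,R\}$, the terms with $\alpha\notin\mathcal B$ contribute
$o(1)$. The same holds for the frequencies of $M_{d,s}$ and $C_{d,s}$
outside $\mathcal B$. The terms with $\alpha\in\mathcal B\setminus\{0\}$
correspond to equations $\pi(\alpha)=dka$ with $a\in X$. If
$\alpha/(dk)\in\cX$, then $k\le Q$ by \eqref{e4}. If not, then $k$ is
irregular for $x=da$, because $d\le Z$. By \ref{c1}, all terms of this last
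kind contribute $\lesssim NZ^{-1/2}$. Thus
\[
 V^{d,s}=M_{d,s}-1+o(1),\qquad C^{d,s}=C_{d,s}+o(1),\qquad R^{d,s}=o(1).
\]
In particular, $M_{d,s}\ge0$. By \eqref{e2}, we have
$|C^{dq,s}+R^{dq,s}|\le qV^{d,s}\le3qV^{d,\bar s}$, which gives the stated
inequality.

Only the bound for $M_{d,s}(0)$ remains. Let $k\le Q$. If
$\pi(\cX\cap\frac1{dk}\Lambda)$ has a dissociated subset of size $n$, then
counting subset sums gives $2^n\le(1+2ndkL/\eta)^r$, so $n\lesssim1$. By
\eqref{max}, we have $C_{dk,s}(0)\lesssim N_0$, whence
$M_{d,s}(0)\lesssim N_0$.
\end{proof}

We next show that the parts with large denominator have small $L^1$ norm
on average. Bounding moments through prime factors in this way goes back to
Chang (\cite{Chang2}). Put $S_d=\|C^*_{d,N^2}\|_1$. Since $W_s/W_{N^2}$ is
positive definite, we have $\|C^*_{d,s}\|_1\le S_d$ for all $s\le N^2$.

\begin{lemma}\label{l6}
For $1\le D\le Z$, we have $\sum_{D\le d<2D}S_d\lesssim T\sqrt D$.
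\end{lemma}

\begin{proof}
Let $\sigma_d$ be the sign of $C^*_{d,N^2}$. Let $y_d$ be the polynomial on
$\G$ with coefficients $\widehat\sigma_d(\alpha)W_{N^2}(\alpha)$ for
$|\alpha|\le L$ and $\den(\alpha/d)=d$, and zero otherwise.
Inclusion--exclusion over the sublattices $g\Lambda$ with $g\mid d$ gives
$\|y_d\|_\infty\le\tau(d)+1\lesssim1$. Consider the periodic function
\[
 y(x)=\sum_{D\le d<2D}\sum_\alpha\widehat y_d(\alpha)e(x\pi(\alpha)/d)
 \qquad(x\in\mathbb R).
\]
The mean of $C\bar y$ is $\sum_dS_d+o(1)$.

Fix an even integer $n$ and expand the mean of $|y|^n$. By \eqref{e4}, a
relation $\sum_{i\le n}\pm\pi(\alpha_i)/d_i=0$ is equivalent to
$\sum_{i\le n}\pm\alpha_i/d_i=0$. The contribution of given $d_1,\dots,d_n$
is therefore an integral over $\G$ of a product of dilates of the $y_{d_i}$
and their conjugates, and so is $\lesssim1$. It vanishes unless each $d_i$
divides the product of the others, in which case $d_1\cdots d_n$ is
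squarefull. There are $\lesssim D^{n/2}$ such tuples, so
$\|y\|_n\lesssim\sqrt D$. By \eqref{e3} and H\"older's inequality,
$\|C\|_{n/(n-1)}\lesssim TN^{1/n}$. The lemma follows, as $n$ is arbitrary.
\end{proof}

\section{Estimates for energies and product sets}\label{s4}

For an admissible $U$ and a positive measure $\mu$ on $\G$ with finite
support, define the \emph{energy}
\[
 I_U(\mu)=\iint U(\xi-\xi')\,d\mu(\xi)\,d\mu(\xi')
 =\sum_\alpha\widehat U(\alpha)|\widehat\mu(\alpha)|^2.
\]
It is increasing in $\mu$, because $U\ge0$. We write $I_U^*(\mu)$ for the
last sum without the term $\alpha=0$.

\begin{lemma}\label{l7}
Let $U$ and $\mu\ne0$ be as above.
\begin{enumerate}
\item If $\mu\le\nu$, then
$I_U(\mu)\le I_U^*(\nu)+2\widehat U(0)\|\mu\|\|\nu\|$.
\item Let $\mu'$ be the restriction of $\mu$ to the set where
$U*\mu\le2I_U(\mu)/\|\mu\|$. Then $\|\mu'\|\ge\|\mu\|/2$, and every
polynomial $h$ with $|\widehat h|\le\widehat U$ satisfies
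\[
 \Bigl(\int|h|\,d\mu\Bigr)^2\le U(0)I_U(\mu),\qquad
 \int|h|^2\,d\mu'\le\frac{2U(0)I_U(\mu)}{\|\mu\|}.
\]
\item Let $h$ be a real polynomial with
$0\le\widehat h\le\min\{1,\widehat U\}$. If $I_U(\mu)\lesssim N_0$ and
$|h*h|\gtrsim N_0/\|\mu\|$ on $\supp\mu$, then $\|\mu\|\lesssim\|h\|_1^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Replace one copy of $\mu$ in the double integral by $\nu$, and apply
Cauchy--Schwarz to the nonzero frequencies. This gives
$I_U(\mu)\le\widehat U(0)\|\mu\|\|\nu\|+(I_U(\mu)I_U^*(\nu))^{1/2}$, which
implies the assertion.

\smallskip
2. The bound for $\|\mu'\|$ is Markov's inequality. For any function $g$,
expanding $h$ and applying Cauchy--Schwarz gives
\[
 \Bigl|\int hg\,d\mu\Bigr|^2
 \le U(0)\iint U(\xi-\xi')|g(\xi)g(\xi')|\,d\mu\,d\mu
 \le U(0)\int|g|^2\,(U*\mu)\,d\mu.
\]
Take first $g$ unimodular with $hg=|h|$, and then
$g=\bar h\one_{\supp\mu'}$.

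\smallskip
3. Let $\mu''$ be a restriction of $\mu'$, of mass at least $\|\mu\|/4$, on
whose support $h*h$ has constant sign. Put $g=h*\mu''$. Then
$\|g\|_2^2\le I_U(\mu)\lesssim N_0$. Since $h$ is even,
\[
 \int|hg|\ge\Bigl|\int h*h\,d\mu''\Bigr|\gtrsim N_0.
\]
The set where $|h|\le y$ contributes at most $(y\|h\|_1)^{1/2}\|g\|_2$ to
the left side. This is at most half of the total for some
$y\gtrsim N_0/\|h\|_1$. Applying part 2 to the translates of $h$, we obtain
\[
 N_0\lesssim\frac1y\int h^2|g|
 \le\frac1y\int|h(x)|\int h(x+\xi)^2\,d\mu''(\xi)\,dx
 \lesssim\frac{\|h\|_1N_0^2}{y\|\mu\|}
 \lesssim\frac{\|h\|_1^2N_0}{\|\mu\|}.\qedhere
\]
\end{proof}

The next lemma rests on the multiplicative large sieve
(\cite[Theorem 7.13]{IK}), in the form
\[
 \sum_{p\le y}\ \sum_{\substack{\psi\bmod p\\ \psi\ne\psi_0}}
 \Bigl|\sum_{n\le z}a_n\psi(n)\Bigr|^2\le(y^2+z)\sum_{n\le z}|a_n|^2.
\]

\begin{lemma}\label{l8}
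Fix $\delta>0$ and $j_0\in\N$, and put $P=T^{2+\delta}$. There is a set
$\cP_0$ of $\gtrsim P$ primes $p\equiv2\pmod3$ in $(P,2P]$ with the
following property. Let $p\in\cP_0$, let $0\le j\le j_0$, let
$E_1,\dots,E_j\in[1,4ZQ]$ be powers of two with product $Y$, and let
$K\lesssim T^2$. Let $\cG,\cH\subset(\Z/p\Z)^\times$ be nonempty, with
$\#\cG\lesssim K$. Suppose that each element of $\cH$ lies in
$u_1\cdots u_j\cG$ for $\gtrsim Y$ integer tuples with $1\le u_i\le E_i$.
Then
\[
 Y\lesssim K\qquad\text{and}\qquad\#\cH\lesssim P^{1/4}K/Y.
\]
Under \eqref{GLH}, the factor $P^{1/4}$ can be omitted.
\end{lemma}

\begin{proof}
Let $m(\psi)$ be the mean of $\psi(u_1\cdots u_j)$ over all tuples. For
$1\le J\le4$, the sum $m(\psi)^J$ has length $Y^J$, and the squares of its
coefficients add up to $\lesssim Y^{-J}$. There are $\lesssim1$ choices of
$j,E_1,\dots,E_j$. By the large sieve, at least half of the primes
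$p\equiv2\pmod3$ in $(P,2P]$ therefore satisfy
\[
 \frac1{p-1}\sum_{\psi\ne\psi_0}|m(\psi)|^{2J}\lesssim Y^{-J}+P^{-2}
\]
for all these choices and all $J\le4$. They form the set $\cP_0$.

Put $H=\#\cH$ and $\psi(\cH)=\sum_{z\in\cH}\psi(z)$. Count the incidences in
the hypothesis by means of characters, and divide by $Y$. The result is
$\gtrsim H$, while the principal character contributes
$\lesssim T^{-\delta}H$. By the inequalities of Cauchy--Schwarz and H\"older,
\begin{equation}\label{e7}
 H^2\lesssim\frac K{p-1}\sum_{\psi\ne\psi_0}|\psi(\cH)|^2|m(\psi)|^2
 \lesssim KH^{1+1/J}(Y^{-J}+P^{-2})^{1/J}.
\end{equation}
The case $J=1$ gives $Y\lesssim K$. For $n=HY/K$, the other cases give
$n^{J-1}\lesssim P/Y+Y^{J-1}/P$. We obtain $n\lesssim P^{1/4}$ by taking
$J=2$ if $Y\ge P^{3/4}$, $J=3$ if $P^{1/2}\le Y<P^{3/4}$, and $J=4$ if
$P^{1/4}\le Y<P^{1/2}$. If $Y<P^{1/4}$, the trivial bound $H\lesssim K$
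suffices. Under \eqref{GLH}, we have $|m(\psi)|^2\lesssim1/Y$, and the first
inequality in \eqref{e7} gives $n\lesssim1$.
\end{proof}

\section{Proof of Lemma \ref{l1}}\label{s5}

We shall use Chang's lemma (\cite{Chang1}; see also
\cite[Lemma 4.36]{TV}): if $\Omega\subset\T$ has positive measure and
$0<\beta\le1$, then the set
$\{n:|\widehat{\one_\Omega}(n)|\ge\beta|\Omega|\}$ has dimension
$\ll\beta^{-2}\log(2/|\Omega|)$.

\begin{proof}[Proof of Lemma \ref{l1}]
Take $V$ from Lemma \ref{l4} with $Q=N^{10}$, and put
$w(n)=\sum_{k\le Q}\varrho(k)\one_X(n/k)/k$. Then $\one_X\le w\lesssim1$ and
$\sum_nw(n)\lesssim N$. On $\Z\setminus\{0\}$, the difference
$\widehat V-w$ has $\ell^2$ norm at most $1/N$. Hence $\|V\|_2^2\approx N$,
$\|V\|_1\lesssim T$, and
\begin{equation}\label{e8}
 \langle\one_E,V*\one_{E'}\rangle\lesssim(|E||E'|)^{1/2}+T|E||E'|
 \qquad\text{for all measurable }E,E'\subset\T.
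\end{equation}
For $|E|>0$, define $\kappa(E)=\langle\one_E,V*\one_E\rangle/|E|$, and put
$\kappa(E)=0$ for null sets.

By dyadic decomposition, there is $h\gtrsim N/T$ such that $E=\{V\ge h\}$
satisfies $h^2|E|\approx N$. In particular, $|E|\lesssim T^2/N$. We have
$\langle V,\one_E\rangle\ge h|E|$. In the Fourier expansion of this
pairing, the zero frequency and the error $\widehat V-w$ are negligible.
Thus Cauchy--Schwarz gives
$h^2|E|^2\lesssim N\sum_nw(n)|\widehat{\one_E}(n)|^2$, whence
$\kappa(E)\gtrsim1$.

By Lemma \ref{l3}, we can choose $S\subset E$ with $\kappa(S)\gtrsim1$ so
that
\begin{equation}\label{e9}
 |S'|\gtrsim|S|\qquad\text{whenever }S'\subset E\text{ and }\kappa(S')\gtrsim1.
\end{equation}
We may also assume that $V*\one_S\gtrsim1$ on $S$. Indeed, starting from
$S^{(0)}=S$, let $S^{(i+1)}$ be the part of $S^{(i)}$ where
$V*\one_{S^{(i)}}\ge\kappa(S)/4$. These deletions reduce
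$\langle\one_S,V*\one_S\rangle$ by at most one half, so we can replace $S$
by $\bigcap_iS^{(i)}$.

Put $c=|S|$, $S[t]=S\cap(S-t)$ and $f(t)=|S[t]|$. Since
$\langle V,f\rangle\gtrsim c$, we have $\|f\|_2^2\gtrsim c^2/N$. On the other
hand, $\|f\|_2^2\le c^3$, and $\one_S\le V/h$ gives
$\|f\|_2^2\lesssim(c+T^2c^2)/h^2\lesssim c/h^2$. Taking the geometric mean
of the two upper bounds, we get
\begin{equation}\label{e10}
 c^2/N\lesssim\|f\|_2^2\lesssim c^2/h.
\end{equation}

\begin{claim}\label{c2}
We have $\int f(t)^2\kappa(S[t])\,dt\gtrsim\|f\|_2^2$.
\end{claim}
\begin{proof}[Proof of \ref{c2}]
Write $D_y=\{f\ge y\}$. Some $y$ satisfies $y^2|D_y|\gtrsim\|f\|_2^2$, and by
Lemma \ref{l3} we choose it so that every such value is $\gtrsim y$. Since
$y|D_y|\le c^2$, it follows from \eqref{e10} that $y\gtrsim1/N$. Define
\[
 J(x,z)=|\{v\in S:v-x\in S,\ v+z\in S\}|.
\]
Then $J(x,z)\le f(x+z)$. The lower bound for $V*\one_S$ on $S$ gives
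$\int V(z)J(x,z)\,dz\gtrsim f(x)$. We integrate over $x\in D_y$ and decompose
dyadically, ignoring the values $J<N^{-3}$. This gives $y'>0$ such that the
set of pairs $(x,z)$ with $x\in D_y$ and $J(x,z)\ge y'$ has measure
$m\gtrsim y|D_y|/y'$ with respect to $V(z)\,dx\,dz$. All these pairs have
$x+z\in D_{y'}$. By \eqref{e8} and $y'|D_{y'}|\le c^2$,
\[
 y|D_y|\lesssim y'(|D_y||D_{y'}|)^{1/2}+Tc^2|D_y|.
\]
As $\theta<1/5$, the quantity $Tc^2\lesssim T^5/N^2$ is smaller than $y$ by
a fixed power of $N$. Hence $y'^2|D_{y'}|\gtrsim y^2|D_y|$, and the choice of
$y$ forces $y'\gtrsim y$. Therefore
\[
 \iint V(z)J(x,z)^2\,dx\,dz\ge y'^2m\gtrsim\|f\|_2^2.
\]
Expand $J^2$ with variables $v$ and $v+t$, and integrate first over $x$.
The left side becomes
$\int f(t)\langle\one_{S[t]},V*\one_{S[t]}\rangle\,dt$, as required.
\end{proof}

By \eqref{e8}, we have $\kappa(S[t])\lesssim1$. Thus \ref{c2} provides a set
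$\Omega$ with $\int_\Omega f^2\gtrsim\|f\|_2^2$ on which
$\kappa(S[t])\gtrsim1$. Since $f\le c$, we have $|\Omega|\gtrsim1/N$ by
\eqref{e10}. For $t\in\Omega$, property \eqref{e9} gives $f(t)\gtrsim c$, so
\[
 (V*f)(t)\ge\langle\one_{S[t]},V*\one_{S[t]}\rangle\gtrsim c.
\]
Average over $\Omega$ and expand in Fourier series. We have
$\widehat f\ge0$ and $\sum_n\widehat f(n)=c$, and the zero frequency
contributes only $\lesssim Tc^2$. It follows that
\[
 \sum_nw(n)\widehat f(n)|\widehat{\one_\Omega}(n)|\gtrsim c|\Omega|.
\]
For a suitable $\beta\gtrsim1$, the set
$\Gamma=\{n:|\widehat{\one_\Omega}(n)|\ge\beta|\Omega|\}$ therefore satisfies
$\sum_{n\in\Gamma}w(n)\widehat f(n)\gtrsim c$. By Cauchy--Schwarz,
\eqref{e10} and $w\lesssim1$, we obtain $\sum_{n\in\Gamma}w(n)\gtrsim h$.
Hence $B=\{a\in X:ka\in\Gamma\}$ has size $\gtrsim h\gtrsim N/T$ for some
$k\le Q$. Chang's lemma gives $\dim B\le\dim\Gamma\lesssim1$.
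\end{proof}

\section{Proof of Lemma \ref{l2}}\label{s6}

Suppose that $C_{d,s}$ is large on a set of torsion points. Dividing these
points by primes $q\equiv2\pmod3$ gives a much larger set on which the
majorant is large. By Lemma \ref{l7}, this can happen only if many
multiples of the new points fall into one small set. We repeat these two
steps until Lemma \ref{l8} is violated.

\begin{proof}[Proof of Lemma \ref{l2}]
Suppose that the first assertion fails. Along a subsequence and for some
fixed $\delta>0$, there are then subsets of $X$ of dimension $\lesssim1$ and
size at least $T^{11/2+3\delta}$. Applying Lemma \ref{l3} to the pairs
$(1/\dim B,1/\#B)$, we obtain $B$ satisfying \eqref{max}, with
\begin{equation}\label{e11}
 N_0\ge TP^{9/4},\qquad\text{where }P=T^{2+\delta}.
\end{equation}
Fix an integer $j_0>2/\delta$, and take $\cP_0$ from Lemma \ref{l8}.

We shall choose disjoint sets $\cP_0,\cP_1,\dots$, where $\cP_i$ consists of
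$\gtrsim P_i$ primes $p\equiv2\pmod3$ in $(P_i,2P_i]$, with $P_0=P$ and
$T^{\delta/2}\le P_i\lesssim P$. Let $\nu_i$ give weight $p^{1-r}/\#\cP_i$ to
each point of $\G$ of order $p\in\cP_i$. Then $\|\nu_i\|\approx P_i$, and
\eqref{e5} implies
\begin{equation}\label{e12}
 \widehat\nu_i(\alpha)=\frac1{\#\cP_i}\sum_{p\in\cP_i}
 \bigl(p\one_{p\Lambda}(\alpha)-p^{1-r}\bigr)\lesssim1
 \qquad\text{for }0<|\alpha|\le\exp(N^{o(1)}).
\end{equation}
Below, $\nu$ is either $\nu_0*\dots*\nu_j$ with $j\le j_0$, or the unit mass
at $0$. In the first case it is supported on the points of order
$p_0\cdots p_j$ with $p_i\in\cP_i$, and the weight of a point depends only
on its order. For such a point, put
$\varphi(\xi)=p_1\cdots p_j\xi\in\supp\nu_0$.

Call $\cE\subset\supp\nu$ \emph{tame} if $I_U(\nu|_{\cE})\lesssim N_0$ for all
admissible $U$. Let $D$ be a power of two, and let $K\gtrsim1$ satisfy
$DK\lesssim T^2$. A \emph{$(D,K)$-configuration} for $\nu$ consists of sets
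$\cE_d\subset\supp\nu$ and scales $\exp(-N^{o(1)})\le s_d\lesssim\|\nu\|$,
indexed by $\gtrsim D$ integers $d\in[D,2D)$, such that the points of $\cE_d$
have order prime to $d$, and
\[
 \nu(\cE_d)\approx K,\qquad|C_{d,s_d}|\gtrsim N_0/K\ \text{ on }\cE_d.
\]
Every measure $\nu$ that we use will satisfy $\|\nu\|\lesssim P^2$. By
\eqref{e11}, all scales then stay below $N^2$.

\begin{claim}\label{c3}
Take a $(D,K)$-configuration for $\nu$ whose sets are tame. Let $\cP_i$ be
the next set of primes, with $P_i\approx P/(DK)$, and suppose that
$\nu^+=\nu*\nu_i$ has mass $\lesssim P^2$. Then there are a scale
$\exp(-N^{o(1)})\le s\lesssim\|\nu^+\|$ and, for $\gtrsim D$ of the indices
$d$, sets $\cS_d\subset\supp\nu^+$ of points of order prime to $d$, with
\begin{equation}\label{e13}
 \nu^+(\cS_d)\approx P/D,\qquad M_{d,s}\gtrsim N_0D/P\ \text{ on }\cS_d.
\end{equation}
If $\xi\in\cS_d$ and $q\in\cP_i$ divides its order, then $q\xi\in\cE_d$.
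\end{claim}
\begin{proof}[Proof of \ref{c3}]
Fix $d$ and $q\in\cP_i$ with $q\nmid d$. Form a measure $\mu$ by spreading
the weight of each $y\in\cE_d$ equally over the $q^r$ solutions of
$q\xi=y$. Put $h=C_{dq,qs_d}$ and $U=M_{dq,qs_d}$. Then
$I_U(\mu)=I_{U_q}(\nu|_{\cE_d})\lesssim N_0$. The function $U*\mu$ is constant
on each fibre $\{q\xi=y\}$, so the measure $\mu'$ of Lemma \ref{l7}.2
consists of whole fibres. The mean of $h$ on the fibre over $y$ is
$C_{d,s_d}(y)$. Hence
\[
 \|\mu'\|\approx K,\qquad\int|h|\,d\mu'\gtrsim N_0,\qquad
 \int|h|^2\,d\mu'\lesssim N_0^2/K.
\]
By Cauchy--Schwarz, $|h|\gtrsim N_0/K$ on a set of $\mu$-mass $\approx K$.
Each fibre has exactly one point of order prime to $q$, and we discard
these points at a cost $\lesssim K/q$. The remaining points satisfy
$\nu^+(\xi)=q\mu(\xi)/\#\cP_i\approx\mu(\xi)$. By Lemma \ref{l5}, they also
satisfy $M_{d,s}(\xi)\gtrsim N_0/(qK)\approx N_0D/P$, where
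$s=\overline{qs_d}$. There are $\lesssim1$ possible values of $s$. One of them
occurs for $\gtrsim D$ indices $d$ with $\gtrsim P_i$ primes $q$ each. We
obtain $\cS_d$ by taking the union over these primes.
\end{proof}

\begin{claim}\label{c4}
Let $\cS_d$ be as in \ref{c3}, suppose that these sets are tame, and let
$\cS$ be their union. Then there are a power of two $E\le4ZQ$ and a
$(D',K')$-configuration for $\nu^+$, with all its $\bar s_d$ equal, such that
\begin{equation}\label{e14}
 P\lesssim D'K'E.
\end{equation}
Every point of this configuration lies in $u\cS$ for $\gtrsim E$ positive
integers $u\le E$ prime to its order.
\end{claim}
\begin{proof}[Proof of \ref{c4}]
Put $\rho=N_0D/P$, and expand $M_{d,s}$ by \eqref{e6}. The constant term is
$\lesssim T$, which is negligible compared with $\rho$. An element of $\cX$
with denominator $b>Z$ occurs only when $k$ is a multiple of
$b/\gcd(b,d)>Z/d$. Such elements contribute $\lesssim Nd/Z=o(1)$ in total.
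Thus
\begin{equation}\label{e15}
 \sum_{k\le Q}\frac{\varrho(k)}k\sum_{\substack{bu=dk\\b\le Z}}
 |C^*_{b,s/u}(u\xi)|\gtrsim\rho\qquad(\xi\in\cS_d).
\end{equation}
Tameness and Lemma \ref{l7}.2, with $U(\xi)=M_{b,s/u}(u\xi)$, give
\begin{equation}\label{e16}
 \int_{\cS_d}|C^*_{b,s/u}(u\xi)|\,d\nu^+(\xi)\lesssim N_0\approx\rho\,\nu^+(\cS_d).
\end{equation}
The sum of $\tau(k)^2/k$ over those $k\le Q$ that are divisible by the square
of a prime exceeding $T^{\delta/2}$ is $\lesssim T^{-\delta/2}$. The same sum
over those with $\tau(k)>N^\omega$ is $\lesssim N^{-\omega}$. Let $\omega\to0$
sufficiently slowly. By \eqref{e16} and Markov's inequality, we can omit both
kinds of $k$ and retain \eqref{e15} on at least half of the mass of each
$\cS_d$. For the remaining $k$ we have $\tau(dk)\lesssim1$. By \eqref{e1},
those with $\varrho(k)\ne0$ make $dk$ prime to the order of every point of
$\cS_d$. We also omit the terms with $\varrho(k)=0$ or
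$|C^*_{b,s/u}(u\xi)|<1$.

For each remaining term, use \eqref{e6} to choose $g\mid b$ with
\begin{equation}\label{e17}
 |C_{b/g,s/(ug)}(ug\xi)|\ge|C^*_{b,s/u}(u\xi)|/\tau(b).
\end{equation}
The \emph{type} of the term consists of $\sigma=\overline{s/(ug)}$ and the
largest powers of two $Y,D_1,D',\lambda$ not exceeding $k$, $b$, $b/g$ and
$|C^*_{b,s/u}(u\xi)|$, respectively. There are $\lesssim1$ types. We can
therefore fix one that contributes $\gtrsim\rho$ to \eqref{e15} for a set of
pairs $(d,\xi)$ of total mass $\gtrsim P$. Put $K'=N_0/\lambda\gtrsim1$.

For a quadruple $v=(d,k,b,g)$, let $\cS(v)$ be the set of $\xi\in\cS_d$ for
which it gives a term of this type. Then
\[
 \sum_v\nu^+(\cS(v))\gtrsim P\qquad\text{and}\qquad
 \frac\lambda Y\sum_v\nu^+(\cS(v))\gtrsim\rho P=DN_0.
\]
There are $\lesssim DY$ quadruples, and $\nu^+(\cS(v))\lesssim K'$ by
\eqref{e16}. The first inequality thus gives $P\lesssim DYK'$, which is
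\eqref{e14} with $E=4DY/D'$. The second shows that $\gtrsim DY$ quadruples
satisfy $\nu^+(\cS(v))\approx K'$. We keep only these.

For each of them, apply Lemma \ref{l7}.3 to the image of $\nu^+|_{\cS(v)}$
under multiplication by $u$, with $h=C^*_{b,\sqrt2s/u}$ and
$U=M_{b,\sqrt2s/u}$. The energy is $\lesssim N_0$ by tameness, and
$h*h=C^*_{b,s/u}$. We conclude that $K'\lesssim S_b^2$. Since $bu=dk$ has
$\lesssim1$ divisors, a pair $(b,u)$ comes from $\lesssim1$ quadruples. As
$u\le4DY/D_1$, at least $\gtrsim D_1$ different values of $b$ occur. By
Lemma \ref{l6}, one of them has $S_b\lesssim T/\sqrt{D_1}$. Therefore
$D'K'\le D_1K'\lesssim T^2$.

Likewise, $\gtrsim D'E$ different pairs $(d',u')=(b/g,ug)$ occur, and they
lie in $[D',2D')\times[1,E]$. So $\gtrsim D'$ values of $d'$ occur with
$\gtrsim E$ values of $u'$ each. Fix such a $d'$. For each of its $u'$, choose
a corresponding $v$ and put $\cH_{u'}=u'\cS(v)$. Multiplication by $u'$
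preserves the orders of the points of $\cS(v)$ and is injective on this set,
so $\nu^+(\cH_{u'})\approx K'$. By \eqref{e17} and Lemma \ref{l5},
\[
 3M_{d',\sigma}\ge|C_{d',s/u'}|\gtrsim\lambda\qquad\text{on }\cH_{u'}.
\]
On the other hand, \eqref{e11} and \eqref{e12} give
$\int M_{d',\sigma}\,d\nu^+\lesssim N_0+TP^2\lesssim N_0$. The union of the
sets $\cH_{u'}$ therefore has mass $\lesssim K'$. Consequently, at least half
of $\sum_{u'}\nu^+(\cH_{u'})$ comes from points lying in $\gtrsim E$ of these
sets. Some $\cH_{u'}$ contains a set $\cE_{d'}$ of such points with mass
$\approx K'$. Taking $s_{d'}=s/u'$ completes the configuration.
\end{proof}

\begin{claim}\label{c5}
Let $\nu=\nu_0*\dots*\nu_j$, and let $\cH\subset\supp\nu_0$ satisfy
$P_1\cdots P_j\,\nu_0(\cH)\lesssim P^{5/4}$. Every $\cE\subset\supp\nu$ with
$\varphi(\cE)\subset\cH$ and $\nu(\cE)\lesssim P$ is tame.
\end{claim}
\begin{proof}[Proof of \ref{c5}]
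Let $\mathcal M$ be the set of products $p_1\cdots p_j$, and put
$\mu_0=\nu_0|_{\cH}$. For each $m\in\mathcal M$, give weight
$m^{1-r}\mu_0(m\xi)/\#\mathcal M$ to every $\xi\in\G$, and let $\mu$ be the
sum of these measures. Then $\nu|_{\cE}\le\mu$, $\|\mu\|\lesssim P^{5/4}$, and
\[
 \widehat\mu(\alpha)=\sum_{m\in\mathcal M:\ \alpha\in m\Lambda}
 \frac m{\#\mathcal M}\,\widehat\mu_0(\alpha/m).
\]
Here $m\lesssim\#\mathcal M$. Let $U$ be admissible. By \eqref{e5}, the sum has
$\lesssim1$ terms at each nonzero frequency of $U$. Using Lemma \ref{l7}.1 for
$\mu_0\le\nu_0$, and then \eqref{e12} and \eqref{e5}, we obtain
\[
 I_U^*(\mu)\lesssim\sum_{m\in\mathcal M}I_{U_m}(\mu_0)
 \lesssim\sum_{m\in\mathcal M}\Bigl(\sum_{\alpha\ne0}\widehat U(m\alpha)
 +TP\|\mu_0\|\Bigr)\lesssim N_0+TP^{9/4}.
\]
A second application of Lemma \ref{l7}.1 gives
$I_U(\nu|_{\cE})\lesssim N_0+TP^{9/4}$, and \eqref{e11} finishes the proof.
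\end{proof}

We now start the iteration. Each element of $B$ has a lift in
$\cX\cap\Lambda$ of norm at most $\sqrt\Delta$, so
$C_{1,\sqrt\Delta}(0)\gg N_0$. Thus the tame set $\{0\}$ is a
$(1,1)$-configuration for the unit mass at $0$. Applying \ref{c3} with
$\cP_0$ gives a set $\cS_1$ with $\nu_0(\cS_1)\approx P$, which is tame by
\ref{c5}.

For $\xi$ of order $p\in\cP_0$, consider the quantities
\[
 \frac1D\sum_{\substack{D\le d<2D\\d\le Z}}\ \sum_{u=1}^{p-1}M_{d,\sigma}(u\xi),
\]
where $D\le Z$ is a power of two and $\sigma$ is one of the $\lesssim1$
scales that can occur in \ref{c4}. By \eqref{e12}, each has mean
$\lesssim N_0$ with respect to $\nu_0/\|\nu_0\|$. After deleting at most half
of the mass of $\cS_1$, we may assume that all of them are $\lesssim N_0$ on
$\cS_1$. Now \ref{c4} gives a $(D_0,K_0)$-configuration for $\nu_0$. Let $\cG$
be the union of its sets, and put $K=D_0K_0\lesssim T^2$. On $\cE_d$ we have
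$M_{d,\sigma}\gtrsim N_0/K_0$, and each point of $\cG$ is a multiple of a
point of $\cS_1$. Hence every cyclic subgroup of order $p\in\cP_0$ contains
$\lesssim K$ points of $\cG$.

For $0\le j\le j_0$, we construct a $(D_j,K_j)$-configuration for
$\nu_0*\dots*\nu_j$ and powers of two $E_1,\dots,E_j$, with product $Y_j$,
that have the following two properties.
\begin{enumerate}
\item For each point $y$ of the configuration, $\varphi(y)\in u_1\cdots u_j\cG$
for $\gtrsim Y_j$ tuples with $1\le u_i\le E_i$.
\item We have $P_1\cdots P_j\cdot P/(D_jK_j)\lesssim PY_j/K$.
\end{enumerate}
Both hold for $j=0$. Suppose that they hold for some $j$, and let $\cH$ be
the image of the configuration under $\varphi$. Apply Lemma \ref{l8} in each
cyclic subgroup of order $p\in\cP_0$ that meets $\cH$. There are at most
$2p^{r-1}$ such subgroups for each $p$, so
\begin{equation}\label{e18}
 Y_j\lesssim K\qquad\text{and}\qquad\nu_0(\cH)\lesssim P^{1/4}K/Y_j.
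\end{equation}
If $j<j_0$, choose $P_{j+1}$ within a bounded factor of
$P/(D_jK_j)\gtrsim T^\delta$, so that $(P_{j+1},2P_{j+1}]$ misses the earlier
ranges. Let $\cP_{j+1}$ consist of the primes $p\equiv2\pmod3$ in this range.
Property 2 and \eqref{e18} give
\[
 P_1\cdots P_{j+1}\lesssim P\qquad\text{and}\qquad
 P_1\cdots P_{j+1}\,\nu_0(\cH)\lesssim P^{5/4}.
\]
By \ref{c5}, the sets of the configuration are tame, so \ref{c3} applies.
The resulting sets satisfy $\varphi(\cS_d)\subset\cH$, and so they too are tame
by \ref{c5}. Then \ref{c4} gives the next configuration and the number
$E_{j+1}$. Property 1 follows from $\varphi(u\xi)=u\varphi(\xi)$, and property
2 follows from \eqref{e14}.

By \eqref{e14}, we have $E_j\gtrsim P/(D_jK_j)\gtrsim T^\delta$ for every
$j\ge1$. Hence \eqref{e18} gives
$T^{j_0\delta}\lesssim Y_{j_0}\lesssim T^2$, contrary to the choice of $j_0$.
This proves the first assertion.

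Under \eqref{GLH}, the factor $P^{1/4}$ is absent from \eqref{e18}. We may
then replace $P^{5/4}$ by $P$ in \ref{c5}, and \eqref{e11} by
$N_0\ge TP^2$. The same argument gives $\#B\lesssim T^5$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AK} N. Alon and D. J. Kleitman, \emph{Sum-free subsets}, in: A
Tribute to Paul Erd\H{o}s, Cambridge Univ. Press, 1990, 13--26.

\bibitem{BK} M. Bateman and N. H. Katz, \emph{New bounds on cap sets},
J. Amer. Math. Soc. \textbf{25} (2012), 585--613.

\bibitem{Bedert} B. Bedert, \emph{Large sum-free subsets of sets of integers
via $L^1$-estimates for trigonometric series}, arXiv:2502.08624.

\bibitem{Bourgain} J. Bourgain, \emph{Estimates related to sumfree subsets of
sets of integers}, Israel J. Math. \textbf{97} (1997), 71--92.

\bibitem{Chang1} M.-C. Chang, \emph{A polynomial bound in Freiman's theorem},
Duke Math. J. \textbf{113} (2002), 399--419.

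\bibitem{Chang2} M.-C. Chang, \emph{The Erd\H{o}s--Szemer\'edi problem on sum
set and product set}, Ann. of Math. \textbf{157} (2003), 939--957.

\bibitem{EGM} S. Eberhard, B. Green and F. Manners, \emph{Sets of integers with
no large sum-free subset}, Ann. of Math. \textbf{180} (2014), 621--652.

\bibitem{Erdos} P. Erd\H{o}s, \emph{Extremal problems in number theory}, Proc.
Sympos. Pure Math. \textbf{8}, Amer. Math. Soc., 1965, 181--189.

\bibitem{HZ1} D. Han and Q. Zhong, \emph{The lower bound for sum-free subsets
of sets of integers}, arXiv:2611.38923.

\bibitem{HZ2} D. Han and Q. Zhong, \emph{Power bounds for sum-free subsets of
sets of integers}, arXiv:2612.43673.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer.
Math. Soc., 2004.

\bibitem{Roth} K. F. Roth, \emph{On cosine polynomials corresponding to sets of
integers}, Acta Arith. \textbf{24} (1973), 87--98.

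\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge Univ.
Press, 2006.

\bibitem{Zhang} X. Zhang, \emph{A logarithmic saving in the sum-free subset
problem}, arXiv:2611.31828.

\end{thebibliography}
\end{document}
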